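# Nagata compactification for algebraic stacks with finite stabilizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separated algebraic stack of finite type with finite stabilizers is an open substack of a proper stack with finite stabilizers. This holds over any quasi-compact and quasi-separated base scheme, and more generally over a base stack with quasi-finite separated diagonal. No tameness, normality, projectivity or global quotient hypothesis is needed. In particular, the theorem applies to wild Deligne–Mumford stacks in positive and mixed characteristic. Over a field whose characteristic exceeds an explicit function of the dimension, every separated Deligne–Mumford stack of finite type has a compactification that is again Deligne–Mumford.

## 1. Introduction

Nagata's theorem factors a separated morphism of finite type into an open immersion followed by a proper morphism. It is the geometric input to Deligne's construction of $Rf_!$ by gluing two pseudo functors [De]. For stacks this input has been missing. Zheng [Zh] developed the gluing of three or more pseudo functors because compactifying coarse spaces only factors a morphism of Deligne–Mumford stacks into three pieces.

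To my knowledge, the best previous results are the following.

- Conrad, Lieblich and Olsson [CLO], extending work of Raoult, proved Nagata's theorem for algebraic spaces. They remark that new ideas are needed for Deligne–Mumford stacks.
- Kresch [Kr, Thm. 5.3] compactified separated Deligne–Mumford quotient stacks with quasi-projective coarse space over a field of characteristic zero.
- Rydh [R3, Thm. F] compactified separated Deligne–Mumford stacks in characteristic zero and, more generally, strictly tame ones. He also proposed a program for wild ramification based on Artin–Schreier stacks [R4].

A *compactification* of $\mathcal X\to\mathcal S$ is a factorization $\mathcal X\to\overline{\mathcal X}\to\mathcal S$ into an open immersion and a proper morphism with finite diagonal.

**Theorem A.** *Let $\mathcal S$ be a quasi-compact algebraic stack with quasi-finite separated diagonal. Every morphism of algebraic stacks $\mathcal X\to\mathcal S$ of finite type with finite diagonal has a compactification.*

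A morphism has finite diagonal exactly when it is separated and has quasi-finite diagonal. So the hypothesis on the diagonal is necessary, and it holds for every separated morphism of Deligne–Mumford stacks. Section 7 shows that a separated stack with positive-dimensional stabilizers need not be open in any proper stack.

The construction may introduce non-reduced stabilizers on the boundary. A second construction avoids them when the characteristic is large compared with the dimension. For $n\ge1$ put
$$\nu(n)=n^{\lfloor\sqrt{n-1}\rfloor}.$$
Thus $\nu(n)=n$ for $n\le4$.

**Theorem B.** *Let $k$ be a field of characteristic $p>\nu(n)$. Let $\mathcal X\to\mathcal S$ be a separated morphism between Deligne–Mumford stacks of finite type over $k$ with quasi-compact separated diagonals. If $\dim\mathcal X\le n$, then there is a compactification with $\overline{\mathcal X}$ Deligne–Mumford.*

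The stabilizers of $\mathcal X$ may have order divisible by $p$. Theorem B covers all surfaces for $p\ge3$, and all stacks of dimension at most four for $p\ge5$. I do not decide whether $\overline{\mathcal X}$ can be chosen Deligne–Mumford when $p\le\nu(n)$ or in mixed characteristic.

**Method.** The main new tool is the stack of pairs consisting of a vector space and an effective zero-cycle that spans it. This stack is proper with finite diagonal over $\mathbf Z$, because it has a finite cover by a Grassmannian. Every quasi-projective stack maps representably to a thickening of such a stack (§3). The general case follows by blowing up the boundary and gluing along étale neighborhoods, in the spirit of Rydh's étale dévissage (§§4–5). For Theorem B we add tame stabilizers to obtain a quotient by a finite group, compactify equivariantly, and then remove the added stabilizers (§6).

## 2. Conventions and preliminaries

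Let $R$ be a noetherian ring. An algebraic stack is *admissible* if it is of finite type over $R$ with finite diagonal. Morphisms between admissible stacks are of finite type with finite diagonal. By taking schematic closures, we always arrange that a stack is schematically dense in its compactification.

An *affine flat cover* of a stack is a finite locally free surjection from an affine scheme. A vector bundle of rank $r$ is *faithful* if all geometric stabilizer group schemes act faithfully on its fibres. Equivalently, the associated morphism to $B\mathrm{GL}_r$ is representable. Faithfulness is preserved by pullback along representable morphisms.

A *Nisnevich covering* is an étale morphism of finite type through which every field-valued point lifts. If a point $y$ of a noetherian scheme lifts to an étale scheme with trivial residue extension, so does every point of a dense open subset of $\overline{\{y\}}$. The set of such points is therefore open in the constructible topology, which is compact. Hence a family of étale morphisms that lifts all points has a finite subfamily that does so.

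An *étale neighborhood* of a closed subset is an étale morphism that is an isomorphism over that subset with its reduced structure.

We use the following results.

**(K)** An admissible stack has a coarse space $\pi\colon\mathcal X\to X$. The space $X$ is separated and of finite type over $R$. The morphism $\pi$ is a proper quasi-finite homeomorphism, and its formation commutes with flat base change [KM], [Ol, Thm. 11.1.2].

**(Z)** A representable, separated, quasi-finite morphism of noetherian stacks is an open immersion followed by a finite morphism [LMB, 16.5]. A quasi-coherent sheaf on a noetherian stack is the union of its coherent subsheaves [LMB, 15.4].

**(S)** A separated algebraic space of finite type over $R$ is open in a proper one [CLO]. A noetherian algebraic space has a Nisnevich covering by an affine scheme. A proper morphism of noetherian algebraic spaces that is an isomorphism over an open $U$ is dominated by a blow-up with centre disjoint from $U$. For noetherian schemes, such blow-ups are closed under composition [RG, I, §§5.1, 5.7].

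**(G)** Let $\mathcal U\subset\mathcal T$ be open and let $\mathcal T'\to\mathcal T$ be an étale neighborhood of the complement. Algebraic stacks over $\mathcal U$ and $\mathcal T'$, with an isomorphism over $\mathcal U\times_{\mathcal T}\mathcal T'$, glue to an algebraic stack over $\mathcal T$. Morphisms glue likewise [R1, Thms. B, C and §3].

**Lemma 2.1.** *Let $\mathcal X\to\mathcal S\to\mathcal T$ be morphisms of noetherian stacks, both of finite type with finite diagonal. Suppose there is a representable quasi-finite $\mathcal T$-morphism $\mathcal X\to\mathcal P$, where $\mathcal P\to\mathcal T$ is proper with finite diagonal. Then $\mathcal X\to\mathcal S$ has a compactification. It can be chosen Deligne–Mumford if $\mathcal P$ and $\mathcal S$ are.*

*Proof.* The graph $\mathcal X\to\mathcal X\times_{\mathcal T}\mathcal S$ is finite. So $\mathcal X\to\mathcal P\times_{\mathcal T}\mathcal S$ is representable, quasi-finite and separated. Apply (Z). ∎

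**Lemma 2.2.** *Let $\mathcal Y$ be an algebraic stack locally of finite type over $R$. If there is a finite surjection $\mathcal T\to\mathcal Y$ with $\mathcal T$ admissible and proper, then $\mathcal Y$ is admissible and proper.*

*Proof.* The pullback of $\Delta_{\mathcal Y}$ along the finite surjection $\mathcal T\times\mathcal T\to\mathcal Y\times\mathcal Y$ is $\mathcal T\times_{\mathcal Y}\mathcal T\to\mathcal T\times\mathcal T$. This is finite, because its source is finite over $\mathcal T$ and $\mathcal T$ has finite diagonal. Quasi-compactness, separatedness, universal closedness and finiteness of fibres descend along finite surjections. Hence $\Delta_{\mathcal Y}$ is proper and quasi-finite, so it is finite. Finally, $\mathcal Y$ is quasi-compact and universally closed over $R$ because $\mathcal T$ is. ∎

The next lemma is a standard part of Keel–Mori theory.

**Lemma 2.3.** *Let $\mathcal X$ be admissible with coarse space $X$. There is a Nisnevich covering $X_1\to X$, with $X_1$ affine, such that $\mathcal X\times_XX_1$ has an affine flat cover.*

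*Proof.* By (S) we may assume $X$ affine. Choose a quasi-finite flat surjection $T\to\mathcal X$ with $T$ affine [R1, §7]. Let $X^h$ be the henselization of $X$ at a point. Then $T\times_XX^h$ has an open and closed part $T'$ that is finite over $X^h$ and contains the closed fibre.

The morphism $T'\to\mathcal X\times_XX^h$ is finite and flat. Its image is open and contains the closed fibre, so it is surjective. Spread this cover out to an étale neighborhood of the point with trivial residue extension, and take finitely many such neighborhoods. ∎

## 3. Spanning cycles and the quasi-projective case

**Definition 3.1.** Let $E$ be a vector bundle on a noetherian stack $\mathcal X$. A *cycle of degree $d$* in $E$ is a polynomial
$$c=u^d+c_1u^{d-1}+\dots+c_d,\qquad c_i\in\Gamma(\mathcal X,\operatorname{Sym}^iE),$$
whose value at every geometric point $x$ factors in $(\operatorname{Sym}E_x)[u]$ as $\prod_{j=1}^d(u-e_j)$ with $e_j\in E_x$. The cycle *spans at $x$* if the $e_j$ span $E_x$. It is *spanning* if it spans at every $x$.

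Thus $c(x)$ is the Chow form of a zero-cycle in $E_x$. The roots $e_j$ are unique up to order, by unique factorization.

**Proposition 3.2.** *Suppose an admissible stack $\mathcal X$ has a faithful vector bundle with a spanning cycle. Then it has a representable morphism to a proper admissible stack.*

*Proof.* Let the bundle have rank $r$ and the cycle have degree $d$. Let $H$ be the affine space over $R$ whose $B$-points are $\bigoplus_{i=1}^d\operatorname{Sym}^i(B^r)$. Consider the $\mathrm{GL}_r$-equivariant morphism
$$\mu\colon M=(\mathbf A^r)^d\longrightarrow H,\qquad(e_1,\dots,e_d)\longmapsto\prod_j(u-e_j).$$
Applying the $l$-th coordinate functional to the product shows that the $l$-th coordinate of $e_j$ satisfies a monic polynomial over $\mathcal O(H)$. So $\mu$ is finite.

Let $M^\circ\subset M$ be the open set of spanning tuples, and put $H^\circ=H\setminus\mu(M\setminus M^\circ)$. Uniqueness of the roots gives $\mu^{-1}(H^\circ)=M^\circ$. The quotient $[M^\circ/\mathrm{GL}_r]$ is the Grassmannian $\mathrm{Gr}$ of rank $r$ quotients of $\mathcal O^d$. We obtain a finite morphism
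$$\mathrm{Gr}\longrightarrow[H^\circ/\mathrm{GL}_r].$$
Let $\mathcal I$ be the ideal of its schematic image, and let $\mathcal C_m$ be the closed substack defined by $\mathcal I^m$. By Lemma 2.2, every $\mathcal C_m$ is admissible and proper.

The bundle and the cycle define a morphism $\mathcal X\to[H^\circ/\mathrm{GL}_r]$. It is representable because the bundle is faithful. Every geometric point maps into $\mathcal C_1$, so the ideal $\mathcal I\mathcal O_{\mathcal X}$ is nilpotent. Hence the morphism factors through some $\mathcal C_m$. ∎

We construct cycles using three operations.

*Products.* A product of cycles in $E$ is a cycle. It spans wherever one factor does.

*Norms.* Let $q\colon\mathcal X'\to\mathcal X$ be finite locally free of rank $e$, and let $c$ be a cycle of degree $d$ in $q^*E$. The norm of $c$ from $q_*\mathcal O\otimes(\operatorname{Sym}E)[u]$ to $(\operatorname{Sym}E)[u]$ is monic and homogeneous of degree $de$. Its value at $x$ is $\prod_zc(z)^{m_z}$, where $z$ runs over the fibre of $q$ and $m_z$ is the length of that fibre at $z$. So the norm is a cycle, and it spans at $x$ if $c$ spans at some $z$ over $x$. If $e$ is only locally constant, multiply by powers of $u$ to make the degree constant.

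*Extension.* Let $s$ be a section of a line bundle $L$, and let $c$ be a cycle in $E$ over the non-vanishing locus $\mathcal X_s$. For all large $m$, each $s^{mi}c_i$ extends to a section of $\operatorname{Sym}^i(E\otimes L^m)$ that vanishes where $s$ does. The result is a cycle in $E\otimes L^m$ on $\mathcal X$: its roots are $s^me_j$ on $\mathcal X_s$ and zero elsewhere. It spans wherever $c$ does.

**Proposition 3.3.** *Let $\mathcal X$ be admissible. Suppose its coarse space $X$ is a scheme with an ample line bundle $L$. For every vector bundle $E$ on $\mathcal X$, some twist $E\otimes\pi^*L^m$ has a spanning cycle.*

*Proof.* Fix $x\in X$. By Lemma 2.3 there are an affine étale $W\to X$ whose image contains $x$ and an affine flat cover $Z\to\mathcal X_W$. After shrinking, we may assume that $W$ is standard étale over an affine open $X_s$, where $s\in\Gamma(X,L^a)$. Thus $W$ is a principal open subset $\overline W_g$ of a finite free $X_s$-scheme $\overline W$.

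Since $Z$ is affine, $E|_Z$ is generated by finitely many sections $e_j$. Then $\prod(u-e_j)$ is a spanning cycle on $Z$. Perform the following operations in order.

1. Take the norm to $\mathcal X_W$.
2. Extend to $\mathcal X_{\overline W}$ using $g$.
3. Take the norm to $\mathcal X_s$.
4. Extend to $\mathcal X$ using $s$.

For every sufficiently large multiple $m$ of $a$, this gives a cycle in $E\otimes\pi^*L^m$ that spans over the image of $W$. Finitely many such images cover $X$. Choose a common $m$ and multiply the cycles. ∎

Call an admissible stack *quasi-projective* if it has a faithful vector bundle and its coarse space is quasi-projective over $R$. The second condition holds whenever the stack is proper and quasi-finite over a quasi-projective scheme, since the coarse space is then finite over that scheme.

**Theorem 3.4.** *Every quasi-projective stack has a compactification over $R$.*

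*Proof.* Twisting by $\pi^*L$ preserves faithfulness. So Propositions 3.2 and 3.3 give a representable morphism $\mathcal X\to\mathcal C$ with $\mathcal C$ admissible and proper. Let $\overline X$ be a projective compactification of the coarse space. The composite
$$\mathcal X\to\mathcal C\times\mathcal X\to\mathcal C\times\overline X$$
is representable and quasi-finite. Apply Lemma 2.1. ∎

## 4. Blowing up the boundary

Let $\mathcal A$ be an admissible stack with an effective Cartier divisor $D$. A *$D$-blow-up* is the blow-up in a coherent ideal containing a power of the ideal of $D$. The pullback of $D$ to such a blow-up is again an effective Cartier divisor, still denoted by $D$.

The first lemma is the classical flattening by Fitting ideals; compare [RG, I, §5.4].

**Lemma 4.1.** *Let $M$ be a coherent sheaf on $\mathcal A$ that is locally free of rank $r$ off $D$. Let $b$ be the blow-up in $\operatorname{Fit}_r(M)$. Then $b^*M$ has Tor-dimension at most one, and its quotient by the subsheaf of sections supported on $D$ is locally free.*

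*Proof.* Work over a local ring of a smooth chart of the blow-up, with a presentation matrix having $a$ rows. The ideal of $(a-r)$-minors is invertible, so one minor generates it. Write the matrix in blocks as
$$\begin{pmatrix}P&Q\\S&T\end{pmatrix},$$
where $\det P$ is this minor. By Cramer's rule, $P^{-1}Q$ and $SP^{-1}$ have regular entries. Row and column operations therefore give $\operatorname{diag}(P,\,T-SP^{-1}Q)$. The second block vanishes off $D$, so it vanishes. Thus $b^*M\cong\mathcal O^r\oplus\operatorname{coker}P$, where $P$ is injective and is invertible off $D$. ∎

**Lemma 4.2.** *Let $\mathcal A_1\to\mathcal A$ be representable, separated, étale and of finite type. Let $\mathcal B_1\to\mathcal A_1$ be a $D$-blow-up. Then there is a $D$-blow-up $\mathcal B\to\mathcal A$ such that $\mathcal A_1\times_{\mathcal A}\mathcal B\to\mathcal A_1$ factors through $\mathcal B_1$.*

*Proof.* Let $I$ be the ideal defining $\mathcal B_1$. By (Z), $\mathcal A_1$ is open in a stack finite over $\mathcal A$. Let $C$ be the schematic closure of $V(I)$ in that stack, and let $M$ be the pushforward of $\mathcal O_C$ to $\mathcal A$. Then $M$ is coherent and supported on $D$. Apply Lemma 4.1 with $r=0$ to obtain $\mathcal B$.

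Finite pushforward commutes with base change. So $\mathcal O_{C\times_{\mathcal A}\mathcal B}$ has Tor-dimension at most one over $\mathcal B$. Restricting to $\mathcal A_1\times_{\mathcal A}\mathcal B$, we see that the ideal generated by $I$ is flat over $\mathcal B$. It is therefore flat over the étale $\mathcal B$-stack $\mathcal A_1\times_{\mathcal A}\mathcal B$. It is the unit ideal off $D$, so it is invertible. The universal property of $\mathcal B_1$ gives the factorization. ∎

**Lemma 4.3.** *If $\mathcal U=\mathcal A\setminus D$ has an affine flat cover $\rho\colon Z\to\mathcal U$, then some $D$-blow-up of $\mathcal A$ has a faithful vector bundle.*

*Proof.* Every coherent sheaf $F$ on $\mathcal U$ is a quotient of a vector bundle. Indeed, $\mathcal Hom(\rho_*\mathcal O_Z,F)$ is the pushforward of a coherent sheaf on the affine scheme $Z$, so it is a quotient of some $(\rho_*\mathcal O_Z)^{\oplus m}$. Evaluation at $1$ maps it onto $F$.

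Choose a smooth surjection $q\colon T\to\mathcal A$ with $T$ affine. The morphism $q$ is affine, so $\mathscr B=q_*\mathcal O_T$ is a flat algebra of finite type. Let $\mathscr F\subset\mathscr B$ be a coherent subsheaf generating it as an algebra. Choose a surjection $E\to\mathscr F|_{\mathcal U}$ from a vector bundle of constant rank.

The inclusion $j\colon\mathcal U\to\mathcal A$ is affine. Hence $j_*E\times_{j_*j^*\mathscr F}\mathscr F$ surjects onto $\mathscr F$ and restricts to $E$. A sufficiently large coherent subsheaf $\mathscr E$ has the same two properties.

Apply Lemma 4.1 to $\mathscr E$. We obtain $b\colon\mathcal A'\to\mathcal A$ and a vector bundle $E'$, the quotient of $b^*\mathscr E$ by its sections supported on $D$. Since $b^*\mathscr B$ is flat, the map $b^*\mathscr E\to b^*\mathscr B$ factors through $E'$. Its image generates $b^*\mathscr B$ as an algebra.

Let $a$ be a geometric point of $\mathcal A'$. A subgroup scheme of its stabilizer that acts trivially on $E'_a$ therefore acts trivially on the nonempty fibre $T_a$. But the stabilizer acts freely on $T_a$, because $T\times_{\mathcal A}\mathcal A'$ is a scheme. So the subgroup is trivial. ∎

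The last lemma uses limits of local rings under blow-ups, familiar from [FK] and [Te].

**Lemma 4.4.** *Let $Y$ be a separated algebraic space of finite type over $R$, with an effective Cartier divisor $D$. Put $X=Y\setminus D$, and let $X_1\to X$ be a Nisnevich covering. Then there are a $D$-blow-up $Y'\to Y$ and a Nisnevich covering $W\to Y'$, with $W$ affine, such that $W\setminus D\to X$ factors through $X_1$.*

*Proof.* Suppose first that $Y$ is a scheme. Call a point $y$ of a $D$-blow-up $Y'$ *good* if $\operatorname{Spec}\mathcal O^h_{Y',y}\setminus D\to X$ lifts to $X_1$. Such a lift spreads out to an affine étale neighborhood with trivial residue extension. So the good locus is open in the constructible topology, and it suffices to find $Y'$ all of whose points are good.

The $D$-blow-ups form a cofiltered system, and preimages of good points are good. If every $Y'$ has a bad point, compactness gives a compatible system of bad points. Let $O$ be the colimit of their local rings, and let $t\in O$ be an equation of $D$. It is a nonzerodivisor.

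*Claim: $O^h[1/t]$ is a henselian local ring.*

This is clear if $t$ is a unit, so assume it is not. Every finitely generated ideal of $O$ containing a power of $t$ is principal. Indeed, it comes from a coherent ideal on some $Y'$ containing a power of the ideal of $D$, and that ideal can be blown up.

Put $\mathfrak p=\bigcap_mt^mO$. As $O$ is local, each ideal $(a,t^m)$ is generated by $a$ or by $t^m$. It follows that $O\setminus\mathfrak p$ is exactly the set of divisors of powers of $t$. Hence $\mathfrak p$ is prime and $(O/\mathfrak p)[1/t]$ is a field. Any two elements outside $\mathfrak p$ generate a principal ideal, so $O/\mathfrak p$ is a valuation ring. Also $t\mathfrak p=\mathfrak p$.

The ideal $\mathfrak q=\mathfrak pO^h$ satisfies $t\mathfrak q=\mathfrak q$, so it is also an ideal of $O^h[1/t]$. The quotient
$$O^h[1/t]/\mathfrak q=(O/\mathfrak p)^h[1/t]$$
is a domain that is ind-étale over a field, so it is a field. The pair $(O^h,\mathfrak q)$ is henselian. By Gabber's criterion, this property depends only on the non-unital ring $\mathfrak q$ [St, Tag 09XI]. So $(O^h[1/t],\mathfrak q)$ is henselian, which proves the claim.

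By the claim, $\operatorname{Spec}O^h[1/t]\to X$ lifts to the Nisnevich covering $X_1$. Henselization commutes with filtered colimits, so the lift exists at a finite level. This contradicts the choice of bad points.

For general $Y$, choose a Nisnevich covering $V\to Y$ with $V$ affine. The scheme case gives a $D$-blow-up $V'\to V$ and a covering $W'\to V'$. Lemma 4.2 gives $Y'$ with a morphism $V\times_YY'\to V'$. Pull $W'$ back along this morphism, and replace it by the disjoint union of a finite affine open cover. ∎

## 5. Proof of Theorem A

### Step 1. Admissible stacks have compactifications over $R$

Let $\mathcal X$ be admissible with coarse space $X$. By (S) and a blow-up, $X=Y\setminus D$ for a proper algebraic space $Y$ and an effective Cartier divisor $D$. By Lemmas 2.3 and 4.4, after a further blow-up there is a Nisnevich covering $W\to Y$, with $W$ affine, such that $\mathcal X\times_YW$ has an affine flat cover. From now on $Y$ is fixed.

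By noetherian induction there are open subspaces
$$X=A_0\subset A_1\subset\dots\subset A_m=Y$$
such that $W\to Y$ has a section over each reduced stratum $A_i\setminus A_{i-1}$. Remove from $W\times_YA_i$ the points over this stratum that are not on the section. This gives an open $W_i\subset W$ such that $W_i\to A_i$ is an étale neighborhood of $A_i\setminus A_{i-1}$.

A *model* over an open $A\supset X$ is a proper morphism $\mathcal A\to A$ with finite diagonal whose restriction over $X$ is $\mathcal X$, with $\mathcal X$ schematically dense in $\mathcal A$. Then $D$ pulls back to an effective Cartier divisor on $\mathcal A$, and every $D$-blow-up of $\mathcal A$ is again a model.

The stack $\mathcal X$ is a model over $A_0$. Given a model $\mathcal A$ over $A=A_{i-1}$, we construct one over $A_i$.

First apply Lemma 4.3 to $\mathcal A\times_YW$, and then Lemma 4.2 to $\mathcal A\times_YW\to\mathcal A$. After replacing $\mathcal A$ by a $D$-blow-up, we may assume that $\mathcal A\times_YW$ has a faithful vector bundle.

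Next, the coarse space $A^c$ of $\mathcal A$ is proper over $A$, and $A^c\to A$ is an isomorphism over $X$. By (S), some $D$-blow-up $A'\to A$ factors through $A^c$. Replace $\mathcal A$ by the schematic closure of $\mathcal X$ in $\mathcal A\times_{A^c}A'$. The new model is representable over the old one, so the faithful bundle over $W$ persists. The new model is also proper and quasi-finite over $A'$.

The scheme $A'\times_YW_i$ is a blow-up of a quasi-affine scheme, so it is quasi-projective. Hence $\mathcal A\times_YW_i$ is a quasi-projective stack. By Theorem 3.4 and Lemma 2.1, it has a compactification $\mathcal W\to W_i$.

Over the open $A\times_YW_i$, the open immersion $\mathcal A\times_YW_i\to\mathcal W$ is proper and schematically dense. So it is an isomorphism there. By (G), $\mathcal A$ and $\mathcal W$ glue to an algebraic stack over $A_i$. This stack is a model, because the defining conditions are étale local on $A_i$.

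By induction there is a model over $Y$. It is a compactification of $\mathcal X$ over $R$.

### Step 2. Bases of finite type

Suppose $\mathcal S$ is of finite type over $R$, with quasi-finite separated diagonal. Let $\mathbf E$ be the category of representable, separated, étale morphisms $\mathcal T\to\mathcal S$ of finite type. Let $\mathbf D\subset\mathbf E$ consist of those $\mathcal T$ such that every morphism $\mathcal X\to\mathcal T$ of finite type with finite diagonal has a compactification.

By [R1, Thm. 7.2], some surjective $\mathcal T\to\mathcal S$ in $\mathbf E$ has a finite flat cover by a quasi-affine scheme. This $\mathcal T$ is admissible, so it lies in $\mathbf D$ by Step 1 and Lemma 2.1. Rydh's dévissage theorem [R1, Thm. D] now gives $\mathcal S\in\mathbf D$, provided the following three conditions hold for morphisms in $\mathbf E$.

*(i) If $\mathcal T\in\mathbf D$ and $\mathcal T'\to\mathcal T$ is a morphism, then $\mathcal T'\in\mathbf D$.*

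Compactify over $\mathcal T$ and apply Lemma 2.1.

*(ii) If $\mathcal T'\to\mathcal T$ is finite and surjective and $\mathcal T'\in\mathbf D$, then $\mathcal T\in\mathbf D$.*

Given $\mathcal X\to\mathcal T$, compactify $\mathcal X_{\mathcal T'}$ over $\mathcal T'$. Let $\mathcal P$ be the Weil restriction of this compactification to $\mathcal T$. Locally on $\mathcal T$, the stack $\mathcal P$ is a finite product of compactifications of $\mathcal X$. So it is algebraic, and proper with finite diagonal over $\mathcal T$. The natural morphism $\mathcal X\to\mathcal P$ is locally a finite diagonal morphism followed by an open immersion. Apply Lemma 2.1.

*(iii) If $\mathcal U\subset\mathcal T$ is open, $\mathcal T'\to\mathcal T$ is an étale neighborhood of its complement, and $\mathcal U,\mathcal T'\in\mathbf D$, then $\mathcal T\in\mathbf D$.*

Given $\mathcal X\to\mathcal T$, let $\mathcal A$ compactify $\mathcal X_{\mathcal U}$ over $\mathcal U$. Put $\mathcal U'=\mathcal U\times_{\mathcal T}\mathcal T'$. Glue $\mathcal X_{\mathcal T'}$ and $\mathcal A_{\mathcal U'}$ along their common open substack $\mathcal X_{\mathcal U'}$, obtaining $\mathcal X'$.

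The diagonal of $\mathcal X'\to\mathcal T'$ is finite. This is clear over the product of either piece with itself. Over a mixed product it is the graph of $\mathcal X_{\mathcal U'}\to\mathcal A_{\mathcal U'}$, which is finite.

Let $\mathcal W$ compactify $\mathcal X'$ over $\mathcal T'$. As in Step 1, $\mathcal W_{\mathcal U'}=\mathcal A_{\mathcal U'}$. By (G), the stacks $\mathcal A$ and $\mathcal W$ glue, and so do the open immersions of $\mathcal X_{\mathcal U}$ and $\mathcal X_{\mathcal T'}$ into them. The result is a compactification, as can be checked étale locally on $\mathcal T$.

### Step 3. General bases

We use noetherian approximation [R2, Thms. C, D and App. B]. It embeds $\mathcal X$ as a closed substack of a stack $\mathcal X_0$ that is finitely presented over $\mathcal S$ with finite diagonal. It also shows that $\mathcal X_0\to\mathcal S$ is a base change of a morphism $\mathcal X_1\to\mathcal S_1$ with the same properties, where $\mathcal S_1$ is of finite type over $\mathbf Z$ with quasi-finite separated diagonal.

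Compactify $\mathcal X_1\to\mathcal S_1$ by Step 2, pull back to $\mathcal S$, and take the schematic closure of $\mathcal X$. This proves Theorem A. ∎

## 6. Deligne–Mumford compactifications

Let $k$ be a field of characteristic $p>0$, and put $\nu=\nu(n)$.

### Covers with small multiplicities

**Lemma 6.1.** *Let $O=\bar k[[x_1,\dots,x_r]]$, with maximal ideal $\mathfrak m$. The condition $\dim_{\bar k}O/(F_1,\dots,F_r)>\nu$ defines a closed subset $B$ of $(\mathfrak m/\mathfrak m^{\nu+1})^r$ of codimension at least $n$.*

*Proof.* By Nakayama's lemma the condition is equivalent to $\dim O/((F)+\mathfrak m^{\nu+1})>\nu$. So it is a closed condition on $\nu$-jets.

Put $b=\min(r,\lfloor\sqrt{n-1}\rfloor)$. The locus where the linear part of $F$ has corank greater than $b$ is empty or has codimension $(b+1)^2\ge n$. Its complement is covered by open sets on which, after renumbering, $x_1,\dots,x_b,F_{b+1},\dots,F_r$ generate $\mathfrak m$. If $b=0$, these sets do not meet $B$.

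If $b\ge1$, fix $F_{b+1},\dots,F_r$ and reduce modulo them. This reduction is a surjective linear map on $(F_1,\dots,F_b)$, so it suffices to treat $r=b$. Consider the $n$-dimensional linear space of tuples
$$(P(x_1),\dots,P(x_b)),\qquad P(x)=a_1x+\dots+a_nx^n.$$
Each nonzero member has colength at most $n^b\le\nu$. So the cone $B$ meets this linear space only at the origin, and has codimension at least $n$. ∎

The next proof refines the slicing argument of Kresch and Vistoli [KV].

**Proposition 6.2.** *Let $\mathcal X$ be a quasi-projective Deligne–Mumford stack over $k$ of dimension at most $n$. There is a finite flat surjection $Z\to\mathcal X$ from a quasi-projective scheme with the following property. For all but finitely many isomorphism classes of $x\in\mathcal X(\bar k)$, every local ring of $Z_x$ has length at most $\nu$.*

*Proof.* Let $E$ be a faithful bundle, and put $F=(E\oplus\mathcal O)^{\oplus(n+1)}$. Let $Q=\operatorname{Proj}\operatorname{Sym}F$, and let $r$ be its relative dimension over $\mathcal X$.

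A nontrivial automorphism of $x$ acts on $E_x\oplus\bar k$ by a non-scalar matrix. So its fixed locus in $Q_x$ has codimension at least $n+1$. The closed locus $Q^{\mathrm{st}}\subset Q$ of points with nontrivial stabilizer therefore has dimension less than $r$.

The coarse space $Q^c$ is quasi-projective. To see this, take a spanning cycle $c$ of degree $d$ in $F\otimes\pi^*L^m$, by Proposition 3.3. Its coefficients $c_i$ are sections of $(\mathcal O(1)\otimes L^m)^i$ without a common zero on $Q$. The sections $c_i^{d!/i}$ define a proper morphism $Q\to\mathbf P^{d-1}\times X$. It is quasi-finite because $\mathcal O(1)$ is ample on each $Q_x$.

Embed $Q^c$ in a projective space $\mathbf P$. The open substack $Q^\circ=Q\setminus Q^{\mathrm{st}}$ is an open subscheme of $Q^c$. Let $\Lambda$ be the affine space of $r$-tuples of forms of degree $\nu$ on $\mathbf P$. A general tuple has no common zero on $Q^{\mathrm{st}}$. So its zero locus $Z\subset Q$ is a closed subscheme of $Q^\circ$.

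Let $z\in Q^\circ(\bar k)$ lie over $x$. Since $\mathcal X$ is Deligne–Mumford, the morphism $Q_x\to\mathbf P_{\bar k}$ is unramified at $z$. Forms of degree $\nu$ therefore surject onto $\mathcal O_{Q_x,z}/\mathfrak m^{\nu+1}$. By Lemma 6.1, the tuples for which $\mathcal O_{Z_x,z}$ has length greater than $\nu$ form a subset of codimension at least $r+n$ in $\Lambda$. Infinite length is included here.

These pairs (point, tuple) form a closed subset of $Q^\circ\times\Lambda$, defined by a rank condition on relative jets. Since $\dim Q^\circ\le r+n$, this subset has dimension at most $\dim\Lambda$. So a general tuple has only finitely many such points $z$.

In particular, all fibres $Z_x$ are finite. They are nonempty, being intersections of $r$ hypersurfaces in $\mathbf P^r$. So $Z\to\mathcal X$ is finite and surjective. It is flat because its equations form a regular sequence on each fibre of $Q$.

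If $k$ is finite, choose the tuple over a finite extension $k'$ and compose with the finite étale morphism $\mathcal X_{k'}\to\mathcal X$. This does not change the local lengths. ∎

### Extending subgroups of inertia

A *coarsening* is a morphism of stacks that is a coarse moduli space morphism after every flat base change to a scheme. We use the following theorem of Rydh [ATW, Thm. A.1.3].

**(C)** For a stack $\mathcal V$ with finite inertia, coarsenings $\mathcal V\to\mathcal Y$ with $\mathcal Y$ Deligne–Mumford correspond, up to isomorphism, to open and closed subgroups of the inertia $I_{\mathcal V}$. A coarsening corresponds to its relative inertia $I_{\mathcal V/\mathcal Y}$.

For $\mathcal V=[V/G]$ with $G$ finite, such a subgroup is a family of open and closed subschemes $N_g$ of the fixed schemes $V^g$ satisfying
$$N_1=V,\qquad N_g\cap N_h\subset N_{gh},\qquad h(N_g)=N_{hgh^{-1}}.$$

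**Proposition 6.3.** *Let a finite group $G$ act on a quasi-projective $k$-scheme $V$, and let $(N_g)$ be an open and closed subgroup of the inertia of $[V/G]$. Suppose $N_g$ is proper over $k$ whenever $p$ divides the order of $g$. Then there is a projective equivariant compactification $V'$ of $V$ such that $(N_g)$ extends to an open and closed subgroup of the inertia of $[V'/G]$.*

*Proof.* Choose a projective equivariant compactification $\overline V$ whose boundary is a $G$-stable effective Cartier divisor, with ideal $\mathfrak t$. For example, take the schematic closure of $V$ in a product of $|G|$ copies of any projective compactification, and blow up the reduced boundary.

Let $I_g$ be the ideal of $\overline V^g$. Let $J_g$ and $J'_g$ be the ideals of the schematic closures of $N_g$ and $V^g\setminus N_g$. After replacing $\mathfrak t$ by a power, we have for all $g,h$
$$\mathfrak t\subset J_g+J_h+J'_{gh},\tag{1}$$
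$$\mathfrak t\,J_gJ'_g\subset I_g,\tag{2}$$
because these inclusions hold over $V$. Since $J_1=0$, (1) includes $\mathfrak t\subset J_g+J'_g$. We take the power divisible by $|G|$. Then $g$ acts trivially on the fibre of $\mathfrak t$ at every point of $\overline V^g$.

Let $V'$ be the blow-up of $\overline V$ in the product of all the ideals
$$I_g+\mathfrak t^3,\qquad J_g+\mathfrak t,\qquad J'_g+\mathfrak t.$$
It is an equivariant compactification of $V$, and each of these ideals becomes invertible on it.

For $y\in V'$ and a local generator $t$ of $\mathfrak t$, write $\mathfrak a\prec t^j$ at $y$ if $\mathfrak a\mathcal O_y\subset t^j\mathfrak m_y$. When $\mathfrak a+\mathfrak t^j$ is invertible on $V'$, this is equivalent to $t^j\notin\mathfrak a\mathcal O_y$. It is then a closed condition on $y$. Define closed subsets
$$P_g=\{y\in(V')^g: I_g\prec t^3\},\qquad\Sigma_g=\{y\in P_g: J_g\prec t\}.$$
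Then $\Sigma_g\cap V=N_g$ and $\Sigma_1=V'$, and the family $(\Sigma_g)$ is stable under conjugation.

At a point of $P_g$, exactly one of $J_g\prec t$ and $J'_g\prec t$ holds. Both cannot hold, by (1). If neither held, (2) would give $t^3\in I_g\mathcal O_y$. Consequently $\Sigma_g$ is open in $P_g$.

Let $y\in\Sigma_g\cap\Sigma_h$. Since $I_{gh}\subset I_g+I_h$, we have $y\in P_{gh}$. By (1), $J'_{gh}\prec t$ fails at $y$. Hence $y\in\Sigma_{gh}$.

It remains to show that $\Sigma_g$ is open in $(V')^g$. Let $e$ be the order of $g$.

If $p\mid e$, then $N_g$ is closed in $\overline V$. So $J_g$ is the unit ideal along the boundary, and $\Sigma_g=N_g$, which is open.

If $p\nmid e$, we show that $P_g$ is cut out in $(V')^g$ by the open condition $I_g\mathcal O_y\subset t^3\mathcal O_y$. Suppose this condition holds at $y\in(V')^g$. The ideal $I_g\mathcal O_y$ is generated by the elements $gf-f$, with $f$ in the local ring of $\overline V$ at the image of $y$. Write $gf-f=t^3w$. Then
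$$0=\sum_{i=0}^{e-1}g^i(gf-f)=t^3\sum_{i=0}^{e-1}\Bigl(\frac{g^it}{t}\Bigr)^3g^iw.$$
Cancel the nonzerodivisor $t^3$ and evaluate at $y$. The element $g$ acts trivially on the residue field, and $g^it/t$ has value $1$. So $e\,w(y)=0$, which gives $w\in\mathfrak m_y$. Thus $y\in P_g$. It follows that $P_g$ is open, and hence so is $\Sigma_g$. ∎

### Proof of Theorem B

Assume $p>\nu$. We first compactify over $k$ a quasi-projective Deligne–Mumford stack $\mathcal X$ of dimension at most $n$. We may assume $\mathcal X$ connected.

Take $\rho\colon Z\to\mathcal X$ as in Proposition 6.2. Let $d$ be its degree, and let $\Phi\subset|\mathcal X|$ be the finite set of exceptional closed points. Put $\mathscr A=\rho_*\mathcal O_Z$ and $G=\mathfrak S_d$.

The norm of $\mathscr A$ defines an algebra homomorphism $(\mathscr A^{\otimes d})^G\to\mathcal O_{\mathcal X}$ [De, §6.3]. Geometrically, this is the section of the relative symmetric power that sends $x$ to the zero-cycle of $Z_x$. Put
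$$\mathscr B=\mathscr A^{\otimes d}\otimes_{(\mathscr A^{\otimes d})^G}\mathcal O_{\mathcal X},\qquad V=\operatorname{Spec}_{\mathcal X}\mathscr B,\qquad\mathcal X_0=\operatorname{Spec}_{\mathcal X}\mathscr B^G.$$
Then $V$ is finite over $Z$, so it is a quasi-projective scheme. The morphism $\mathcal X_0\to\mathcal X$ is finite and surjective. The morphism $[V/G]\to\mathcal X_0$ is a coarsening with Deligne–Mumford target. Let $(N_g)$ be its relative inertia.

The points of the geometric fibre $V_x$ are the $d$-tuples in which each $z\in Z_x$ occurs $m_z$ times, where $m_z$ is the local length. The relative inertia group at such a point is the stabilizer of the tuple, namely $\prod_z\mathfrak S_{m_z}$. Outside $\Phi$ its order is prime to $p$. This has two consequences.

- If $p$ divides the order of $g$, then $N_g$ lies over $\Phi$. So it is finite over $k$.
- The morphism $\mathcal X_0\to\mathcal X$ is an isomorphism outside $\Phi$, because quotients with stabilizers of order prime to $p$ commute with base change [AOV, Cor. 3.3].

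Proposition 6.3 and (C) give a coarsening $[V'/G]\to\mathcal Y_0$, where $V'$ is projective and $\mathcal Y_0$ is Deligne–Mumford. By the uniqueness in (C), $\mathcal Y_0$ contains $\mathcal X_0$ as an open substack. Étale locally on $\mathcal Y_0$, the morphism $V'\to\mathcal Y_0$ is a quotient map $T\to T/G$ with $T$ étale over $V'$. So it is finite and surjective, and $\mathcal Y_0$ is locally of finite type. By Lemma 2.2, $\mathcal Y_0$ is proper.

Let $\Phi_0\subset|\mathcal X_0|$ be the preimage of $\Phi$. It is a finite set of closed points of $\mathcal Y_0$. Glue $\mathcal X$ and $\mathcal Y_0\setminus\Phi_0$ along $\mathcal X\setminus\Phi$. The resulting Deligne–Mumford stack receives a finite surjection from $\mathcal Y_0$, so it is proper by Lemma 2.2. This compactifies $\mathcal X$.

For the general case, repeat Steps 1 and 2 of §5 with $R=k$, using this result in place of Theorem 3.4. Require all stacks being compactified, all models and all compactifications to be Deligne–Mumford of dimension at most $n$. These conditions are preserved by the boundary modifications, the representable étale base changes and the gluings used there. A finite étale Weil restriction of a Deligne–Mumford stack is Deligne–Mumford. Lemma 2.1 then produces a Deligne–Mumford compactification, of the same dimension as its dense open substack. So both steps apply and prove Theorem B. ∎

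## 7. Consequences and sharpness

Theorem A supplies the factorization needed to glue just two pseudo functors.

**Corollary 7.1.** *Let $\mathcal C$ be the $(2,1)$-category of quasi-compact algebraic stacks with quasi-finite separated diagonal, in a fixed universe, with separated morphisms of finite type. Let $\mathcal A$ and $\mathcal B$ consist of the open immersions and the proper morphisms. For every $2$-category $\mathcal D$, the descent $2$-functor of [Zh],*
$$\mathcal Ps\mathcal Fun(\mathcal C,\mathcal D)\longrightarrow\mathcal{GD}_{\mathcal A,\mathcal B}(\mathcal C,\mathcal D),$$
*is a $2$-equivalence.*

*Proof.* The first main theorem of [Zh] gives this under two hypotheses. The first is that every morphism factors as a morphism of $\mathcal A$ followed by one of $\mathcal B$. This is Theorem A, since all morphisms of $\mathcal C$ have finite diagonal. The second is that two morphisms of $\mathcal B$ with the same target can be completed to a square in $\mathcal B$ that is Cartesian in $\mathcal C$. This holds because proper morphisms are stable under base change. ∎

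**Corollary 7.2.** *Let $R$ be a Dedekind domain with fraction field $K$. Every proper $K$-stack with finite diagonal is the generic fibre of a proper flat $R$-stack with finite diagonal.*

*Proof.* Spread the stack out over some $R[1/f]$, apply Theorem A, and take the schematic closure of the original stack. ∎

**Example 7.3.** Finiteness of the stabilizers cannot be dropped. Let $E$ be an elliptic curve over $K=k((t))$ with non-integral $j$-invariant. Then $BE\to\operatorname{Spec}k[[t]]$ is separated and of finite type.

Suppose $BE$ were open in a proper algebraic stack over $k[[t]]$. After a finite extension $K'/K$, its tautological point would extend over the valuation ring of $K'$. The automorphism group of the extension would be a proper group space with generic fibre $E_{K'}$.

The schematic closure of this generic fibre is a proper commutative group space. For a prime $\ell$ invertible in $k$, its $\ell^m$-torsion is proper and unramified, hence finite and unramified. So inertia acts trivially on the Tate module of $E_{K'}$. By the Néron–Ogg–Shafarevich criterion, $E_{K'}$ has good reduction. This contradicts the choice of $j$.
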